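\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumerate,amsthm,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\G}{\mathbb{G}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\lD}{\operatorname{lD}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\add}{\operatorname{add}}
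\newcommand{\eps}{\epsilon}
\newcommand{\bg}{{\boldsymbol\gamma}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\defn}[1]{{\bf #1}}

\begin{document}

\title[Uniform Mordell-Lang for commutative groups]{Uniform Mordell-Lang for commutative algebraic groups, and polynomial-exponential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform Mordell-Lang theorem for arbitrary commutative algebraic groups over $\Qbar$. It holds for precisely those finite rank groups of complex points which meet the maximal vector subgroup trivially. As consequences, we bound the number of non-degenerate solutions of a polynomial-exponential equation in any number of variables independently of its coefficients and bases, and we answer a question of Hrushovski recorded by Bays, Dobrowolski and Zou.
\end{abstract}

\maketitle

\section{Introduction}
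The Mordell-Lang theorem \cite{Fal91,Fal94,Voj,McQ} says that a subvariety $W$ of a complex semiabelian variety meets a subgroup $\Gamma$ of finite rank in only finitely many points outside the positive-dimensional cosets contained in $W$. For tori and for abelian varieties over $\Qbar$, the number of these points was bounded in \cite{ESS,Rem00} in terms of the ambient group, the degree of $W$ and the rank of $\Gamma$. Bounds which are also uniform in the ambient group are given in \cite{GGK,HLY}.

In the presence of additive factors even finiteness fails, as Pell's equation in $\G_a^2$ shows. Nonetheless, in the course of constructing approximate subgroups in weak general position, Bays, Dobrowolski and Zou \cite[Proposition~3.3]{BDZ} found a form of the theorem which holds in every commutative algebraic group, provided that $\Gamma$ is generated by independent generic points. Following a suggestion of Hrushovski, they asked whether genericity can be weakened to the tuple of generators lying in no proper algebraic subgroup \cite[Question~3.5]{BDZ}.

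Here we determine exactly which subgroups of finite rank satisfy a Mordell-Lang theorem, and we show that they satisfy it uniformly.

\begin{definition}
Let $G$ be a connected commutative algebraic group in characteristic 0, with a fixed embedding in a projective space, and let $W\subseteq G$ be Zariski closed. As in \cite{BDZ}, an algebraic subgroup is \defn{almost semiabelian} if it is connected and has Zariski-dense torsion. A point $w\in W$ is \defn{special} if $w+J\subseteq W$ for some non-trivial almost semiabelian $J\leq G$. We write $W^\circ$ for the set of non-special points. We say $W$ has \defn{complexity} at most $d$ if it is cut out in $G$ by forms of degree $d$.
\end{definition}

\begin{theorem}\label{t:main}
Let $G$ be a connected commutative algebraic group over $\Qbar$, with maximal vector subgroup $V$. There is a function $c_G:\N^2\to\N$ such that the following are equivalent for every subgroup $\Gamma\leq G(\C)$ of finite rank $r=\dim_\Q(\Gamma\otimes\Q)$.
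\begin{enumerate}[(I)]
\item $\Gamma\cap V=0$;
\item $W^\circ\cap\Gamma$ is finite for every closed $W\subseteq G$ over $\C$;
\item $|W^\circ\cap\Gamma|\leq c_G(d,r)$ for every $d$ and every closed $W\subseteq G$ over $\C$ of complexity at most $d$.
\end{enumerate}
\end{theorem}

The content is in (I)$\Rightarrow$(III); for (II)$\Rightarrow$(I), take $W=V$. The case $G=\G_a^r\times\G_m^{l-1}$ gives the following, where $\alpha^x:=\prod_j\alpha_j^{x_j}$.

\begin{corollary}\label{c:polexp}
Let $l\geq2$, let $P_1,\dots,P_l\in\C[x_1,\dots,x_r]$ have degree at most $d$, and let $\alpha_1,\dots,\alpha_l\in(\C^\times)^r$ be such that $\alpha_1^z=\dots=\alpha_l^z$ holds for no $z\in\Z^r\setminus\{0\}$. Then the number of solutions $x\in\Z^r$ of
\[P_1(x)\alpha_1^x+\dots+P_l(x)\alpha_l^x=0\]
for which no proper non-empty subsum vanishes is bounded in terms of $r$, $l$ and $d$ alone.
\end{corollary}

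Finiteness here is due to Laurent \cite{Lau}. Schlickewei and Schmidt \cite{SS} gave a bound which depends also on the degree of a number field containing the data. Schmidt \cite{Sch} removed this dependence for $r=1$, thereby bounding the zero multiplicity of a linear recurrence in terms of its order, and it was removed in \cite{CSZ} for the equation $\alpha^x=P(x)$. As far as we know, the general case was open.

Next, we answer \cite[Question~3.5]{BDZ} positively, for groups over any field of characteristic 0 (see Remark~\ref{r:question}). Write $G_0$ for the Zariski closure of the torsion of $G$. Call $\Gamma\leq G$ \defn{non-degenerate} if no non-zero element of $\Gamma$ maps into a proper algebraic subgroup of $G/V$.

\begin{theorem}\label{t:nondeg}
Let $G$ be a connected commutative algebraic group over an algebraically closed field $K$ of characteristic 0, and let $\Gamma\leq G(K)$ be finitely generated and non-degenerate. For every $d$ there is $c$ such that if $W\subseteq G$ has complexity at most $d$, then all but at most $c$ points $\gamma\in W\cap\Gamma$ satisfy $\gamma+G_0\subseteq W$.

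If $K=\C$ and $G$ is defined over $\Qbar$, then $\Gamma$ need only have finite rank, and $c$ depends only on $G$, $d$ and the rank.
\end{theorem}

In particular, every Zariski-dense cyclic subgroup of an almost semiabelian group is in general position in the strong sense of Elekes and Szab\'o: its intersections with proper subvarieties of bounded complexity are of bounded size.

Our methods also give the classical form of the Mordell-Lang statement in one case where (I) may fail.

\begin{theorem}\label{t:Ga}
Let $G$ be an extension of an abelian variety by $\G_a$ over $\Qbar$, and let $\Gamma\leq G(\Qbar)$ be finitely generated. Then any irreducible subvariety $Y\subseteq G$ in which $Y\cap\Gamma$ is Zariski dense is a coset of an algebraic subgroup.
\end{theorem}

This was proposed in \cite{GHSZ}, where it is proved for extensions of elliptic curves, and for split extensions assuming the Bombieri-Lang conjecture. Geometric counterparts are treated in \cite{MV}. A proof of Vojta's conjecture, and with it Bombieri-Lang, has very recently been announced, as reported in \cite{Ann}. We make no use of it, and we note that it concerns points of bounded degree, whereas Theorem~\ref{t:main} has no such restriction.

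We outline the proof of Theorem~\ref{t:main}. Consider a long tuple of points of $W^\circ\cap\Gamma$, and the images in $G/V$ of their differences. Let $H$ be the height of these images, $\Delta$ their degree, and $N$ the size of the linear relations among them. Estimates of Masser give $N\leq(\Delta H)^{O(1)}$. In the other direction, a counting argument in Section~\ref{s:deg} leads to $\Delta\ll_\eps N^\eps$. Hence $\log N\ll\log H$. By (I), the same relations hold in $G$. After a normalisation they determine the additive co-ordinates of the points, which therefore have height only about $\log H$. In Section~\ref{s:vojta} we show that Vojta's method tolerates additive co-ordinates which are this small, even if $G$ is not split. The pieces are assembled in Section~\ref{s:main}, and the consequences are drawn in Section~\ref{s:app}.

The counting follows the strategy of Pila and Zannier \cite{PZ}, in the form developed by Habegger and Pila \cite{HP}, who also combine it with Masser's estimates and with Vojta's method. Treating polynomial factors as small perturbations goes back to \cite{Lau,SS}, and Galois conjugates are already central in \cite{Sch}.

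\subsection{Setup}
Throughout, $G$ is a connected commutative algebraic group in characteristic 0, with maximal vector subgroup $V$ and maximal torus $T\cong\G_m^t$. Set $S:=G/V$ and $A:=G/(T\times V)$, with quotient maps $\pi:G\to S$ and $p:G\to A$. We write $LG$ for the Lie algebra, and $\bar g$ for $\pi(g)$; we use the bar in the same way on $LG$ and on powers.

\begin{fact}[{\cite[Lemmas~3.1 and 3.2]{BDZ}}]\label{f:decomp}
$G_0$ is almost semiabelian, and $G=G_0\oplus V_0$ for some vector subgroup $V_0$. For each semiabelian subvariety $S'\leq S$ there is a unique almost semiabelian $\lambda(S')\leq G$ with image $S'$, and it is contained in every algebraic subgroup with image $S'$.
\end{fact}

So $w\in W$ is special if and only if $w+J\subseteq W$ for some connected algebraic subgroup $J\not\leq V$. Note also that $W^\circ\cap W'\subseteq(W')^\circ$ for closed $W'\subseteq W$.

Until Section~\ref{s:app}, $G$ and all auxiliary choices are defined over a fixed number field $k\subseteq\C$. Almost semiabelian subgroups of powers of $G$ and of $S$ are then defined over $\Qbar$, since their torsion is dense. The closed sets of complexity at most $d$ form an algebraic family $(W_b)_b$ over $k$, where $b$ is a tuple of coefficients, of length $|b|$ depending only on $G$ and $d$. We use freely that the members of any algebraic family of closed sets have boundedly many irreducible components, each of bounded complexity. The word ``bounded'' and the symbols $\ll$ and $O(\cdot)$ refer to constants depending only on $G$, $d$ and $r$, and on any subscripts shown. We write $h$ for the absolute logarithmic Weil height, and we write line bundles additively.

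\section{Degrees of non-special points}\label{s:deg}
The aim of this section is Proposition~\ref{p:deg}, which bounds degrees in terms of linear relations.

\subsection{Special points}
Let $\Lambda$ be the kernel of $\exp:LG(\C)\to G(\C)$, and $\Lambda_\R$ its real span. Since $\Lambda_\R$ maps onto $LA(\C)$ with kernel $(i\R)^t\subseteq LT(\C)$, we have
\[LG(\C)=\Lambda_\R\oplus\R^t\oplus LV(\C).\]
Use a basis of $\Lambda$ as co-ordinates on $\Lambda_\R$, and let $\cl D\subseteq LG(\C)$ be the set of vectors whose $\Lambda_\R$-co-ordinates lie in $[0,1]$. Then $\exp|_{\cl D}$ is surjective and is definable in the o-minimal structure $\R_{\rm an,exp}$. In this section, ``definable'' refers to this structure.

\begin{lemma}\label{l:list}
For each $d$ there is a finite set $\cl J$ of non-trivial almost semiabelian subgroups of $G$ such that, over any algebraically closed field containing $\Qbar$, a point $w\in W_b$ is special if and only if $w+J\subseteq W_b$ for some $J\in\cl J$.
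\end{lemma}
\begin{proof}
We use the familiar argument that a countable definable set is finite. Work first over $\C$. For a complex subspace $\mathfrak h\leq LG$, the condition $w+\exp(\mathfrak h)\subseteq W_b$ can be tested on the unit ball of $\mathfrak h$, so it is definable in $(b,w,\mathfrak h)$. If $\mathfrak h$ is maximal with this property for given $(b,w)$, then it is the Lie algebra of the Zariski closure of $\exp(\mathfrak h)$. Its image in $LS$ is then $LS'$ for a semiabelian subvariety $S'$. The images arising in this way form a countable definable set, so only finitely many $S'$ occur. By Fact~\ref{f:decomp}, we may take $\cl J$ to consist of the corresponding non-trivial $\lambda(S')$.

For each non-trivial almost semiabelian $J'$, the assertion that $w+J'\subseteq W_b$ implies $\bigvee_{J\in\cl J}w+J\subseteq W_b$ is first-order over $\Qbar$. So it passes to all algebraically closed extensions.
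\end{proof}

\subsection{Non-special points in differential fields}
Let $(F,\partial)$ be an algebraically closed differential field with constant field $C\supseteq\Qbar$. For a commutative algebraic group $J$ over $C$, let $\lD:J(F)\to LJ(F)$ be the logarithmic derivative. It is a homomorphism with kernel $J(C)$, and is functorial in $J$. We use the Ax-Schanuel theorem in the following form.

\begin{fact}[\cite{Ax}; see also \cite{Ber}]\label{f:ax}
Let $J$ be almost semiabelian over $C$, and let $g\in J(F)$ and $x\in LJ(F)$ satisfy $\lD(g)=\partial x$. If $\partial x$ does not lie in the Lie algebra of a proper algebraic subgroup over $C$, then $\trd(x,g/C)\geq\dim J$.
\end{fact}

By an \defn{$m$-configuration} in $F$ we mean a tuple $(b,\bg,\bu)$ from $F$ with $\bg=(\gamma_1,\dots,\gamma_m)\in(W_b^\circ)^m$ and $\bu=(u_1,\dots,u_m)\in LG^m$, such that $\lD(\gamma_i)=\partial u_i$ for all $i$.

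\begin{lemma}\label{l:small}
Let $(b,\bg,\bu)$ be an $m$-configuration with $\trd(b,\bu/C)\leq\kappa$. Then $\partial\bar\bu$ lies in the Lie algebra of a semiabelian subvariety of $S^m$ of dimension at most $\kappa\dim S$.
\end{lemma}
\begin{proof}
Let $J\leq G^m$ be the least connected algebraic subgroup over $C$ with $\partial\bu\in LJ$, and write $J=J_0\oplus V'$ as in Fact~\ref{f:decomp}. We show that $\dim\pi(J_0)\leq\kappa\dim S$.

Up to translation by $C$-points, we have $\bg=(g,v)\in J_0\oplus V'$ and $\bu=(x,v)\in LJ_0\oplus LV'$. So the coset $\bg+J_0$ is defined over $C(b,\bu)$, as is $W_b^m$. By Fact~\ref{f:ax}, $\trd(\bg/C(b,\bu))\geq\dim J_0-\kappa$. Hence, writing $\dim_{\bg}$ for the local dimension,
\[\dim_{\bg}\bigl(W_b^m\cap(\bg+J_0)\bigr)\geq\dim J_0-\kappa.\]

Let $J^{(i)}$ be the projection of $J_0$ to the first $i$ co-ordinates, and let $K_i\leq G$ be the identity component of the kernel of $J^{(i)}\to J^{(i-1)}$. Then $\sum_i\dim K_i=\dim J_0$. Applying the fibre dimension inequality to the successive projections,
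\[\dim_{\bg}\bigl(W_b^m\cap(\bg+J_0)\bigr)\leq\sum_i\dim_{\gamma_i}\bigl(W_b\cap(\gamma_i+K_i)\bigr).\]
If $K_i\not\leq V$, the $i$th summand is less than $\dim K_i$, because $\gamma_i$ is not special. So this happens for at most $\kappa$ values of $i$. If $K_i\leq V$, then the maximal vector subgroup of $J^{(i)}$ is an extension of that of $J^{(i-1)}$ by $K_i$, and so $\dim\pi(J^{(i)})=\dim\pi(J^{(i-1)})$. For the remaining $i$, these dimensions differ by at most $\dim S$.
\end{proof}

The next lemma is a relative of the bound on transcendental points in \cite{HrP}.

\begin{lemma}\label{l:equal}
For all $d$ and $\kappa$ there is $m$ with the following property. If $(b,\bg,\bu)$ is an $m$-configuration in some $F$, and the co-ordinates of $\bu$ span a $C$-subspace of $F$ of dimension at most $\kappa$, then $\partial\bar u_i=\partial\bar u_j$ for some $i\neq j$.
\end{lemma}
\begin{proof}
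Suppose not. By Lemma~\ref{l:list}, the hypotheses are first-order in $b$, $\bg$, $\bu$ and a spanning tuple $e\in F^\kappa$. By compactness and Ramsey's theorem, some $F$ contains $b$, $e$ and an infinite sequence $(\gamma_i,u_i)_{i\geq1}$ which satisfies the hypotheses, is indiscernible over $\Qbar$, and has the $\xi_i:=\partial\bar u_i$ pairwise distinct.

Fix $m$, and let $S'\leq S^m$ be any semiabelian subvariety with $(\xi_2,\xi_4,\dots,\xi_{2m})\in LS'$. Since $LS'$ is defined over $\Qbar$, it also contains the tuple obtained by replacing $\xi_{2j}$ with $\xi_{2j+1}$. Subtracting, $LS'$ contains a non-zero vector supported on the $j$th factor, for each $j$. So $\dim S'\geq m$. But $\trd(b,(u_i)_i/C)\leq|b|+\kappa$, so for large $m$ this contradicts Lemma~\ref{l:small}.
\end{proof}

\subsection{Counting conjugates}
A \emph{block} is a connected definable open subset of a semialgebraic $C^1$ manifold; a point is allowed. We use the Pila-Wilkie theorem in the following form.

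\begin{fact}[{\cite[Theorem~3.6]{Pila}}]\label{f:PW}
Let $(Z_a)_a$ be a definable family of subsets of $\R^q$, and let $\eps>0$. There are a definable family of blocks and a constant $c$ such that for all $a$ and all $N\geq1$, the integer points of $Z_a$ of sup norm at most $N$ are covered by at most $cN^\eps$ of these blocks, each contained in $Z_a$.
\end{fact}

We need a variant, for several projections at once, of the count of semi-rational points in \cite[Section~7]{HP}.

\begin{lemma}\label{l:count}
Let $(Z_a)_a$ be a definable family of subsets of $\R^q\times\R^n$, and let $f_1,\dots,f_l$ be linear maps on $\R^n$. Suppose that no $Z_a$ contains a real analytic arc $(\beta(\tau),z(\tau))$ such that $\trd(\beta/\R)\leq1$ and every $f_j(z(\tau))$ is non-constant. Then for each $\eps>0$ there is $c$ such that for all $a$ and all $N\geq1$, the points $(\beta,z)\in Z_a$ with $\beta\in\Z^q$ of sup norm at most $N$ are covered by at most $cN^\eps$ level sets of the maps $f_j$.
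\end{lemma}
\begin{proof}
By analytic cell decomposition \cite{vdDM}, we may assume that the total space $Z=\{(a,\beta,z):(\beta,z)\in Z_a\}$ is an analytic cell. It is analytically isomorphic, over its projection $Z'$ to the $(a,\beta)$ co-ordinates, to the product of $Z'$ with an open box. Subdividing $Z'$, we may assume that the set $E$ of those $j$ for which $f_j$ is constant on the fibre $Z_{a,\beta}$ does not depend on $(a,\beta)$. For $j\in E$, the map $f_j$ descends to an analytic map $\phi_j$ on $Z'$.

Apply Fact~\ref{f:PW} to $(Z'_a)_a$, and let $B\subseteq Z'_a$ be one of the blocks. Consider those level sets of the maps $\phi_j|_B$, $j\in E$, which have non-empty interior in $B$. By o-minimality they are finite in number, uniformly in $B$. So it suffices to show that they cover $B$.

Suppose they do not. They are closed, so their complement contains a connected Nash manifold $B'$ which is open in $B$. Each $\phi_j$ is analytic and non-constant on $B'$. Hence $B'$ contains a Nash arc $\alpha$ on which all the $\phi_j$ are non-constant; if $B$ is a point, then $E=\emptyset$ and we take $\alpha:=B$. The preimage of $\alpha$ in $Z_a$ is a connected analytic manifold on which each of $f_1,\dots,f_l$ is non-constant. It therefore contains an analytic arc on which they are all non-constant, contrary to assumption.
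\end{proof}

\begin{proposition}\label{p:deg}
For all $d$ and $r$ there is $m$ with the following property. Let $W$ be a complex closed subset of $G$ of complexity at most $d$, and let $\bg\in W^\circ(\C)^m$. Suppose that $a\bg=0$ for an integer $m\times m$ matrix $a$ of rank at least $m-r-1$, with entries of absolute value at most $N$, where $N\geq1$. Then for each $\eps>0$ there are $i\neq j$ such that $\bar\gamma_i-\bar\gamma_j$ is algebraic, of degree $\ll_\eps N^\eps$ over $k$.
\end{proposition}
\begin{proof}
Set $\kappa:=|b|+1+(r+1)\dim G$ and $\kappa':=2\kappa\dim S+(r+1)\dim G+1$, and let $m$ be given by Lemma~\ref{l:equal} for $d$ and $\kappa'$. For a real $m\times m$ matrix $a$ of rank at least $m-r-1$, put
\[Z_a:=\{(\beta,b,\bu):\beta\in\Lambda_\R^m,\ \bu\in\cl D^m,\ a\bu=\beta,\ \exp(u_i)\in W_b^\circ\text{ for all }i\}.\]
This is a definable family, by Lemma~\ref{l:list}. We check that it satisfies the hypothesis of Lemma~\ref{l:count} for the maps $f_{ij}:=\bar u_i-\bar u_j$, $i\neq j$.

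Take an analytic arc $(\beta,b,\bu)(\tau)$ in $Z_a$ with $\trd(\beta/\R)\leq1$. Then $(b,\exp\bu,\bu)$ is an $m$-configuration in the algebraic closure of the field of meromorphic germs at a point of the arc, and $\trd(b,\bu/\C)\leq\kappa$ by the condition on the rank of $a$. By Lemma~\ref{l:small}, $\bar\bu(\tau)$ stays in a complex affine space of dimension at most $\kappa\dim S$, and hence so does $\bar\beta(\tau)=a\bar\bu(\tau)$. Since $\Lambda_\R\cap LV=0$, it follows that $\beta(\tau)$ stays in a real affine space of dimension at most $2\kappa\dim S$. Using the rank of $a$ again, $\bu(\tau)$ stays in a complex affine space of dimension less than $\kappa'$. By Lemma~\ref{l:equal}, some $f_{ij}$ is constant on the arc, as required.

Now let $W=W_b$, $\bg$ and $a$ be as in the statement. For $\sigma\in\operatorname{Aut}(\C/k)$, choose $\bu_\sigma\in\cl D^m$ with $\exp\bu_\sigma=\bg^\sigma$. Then $(a\bu_\sigma,b^\sigma,\bu_\sigma)\in Z_a$, and $a\bu_\sigma\in\Lambda^m$ has co-ordinates of absolute value at most $mN$. By Lemma~\ref{l:count}, the group $\operatorname{Aut}(\C/k)$ is covered by $O_\eps(N^\eps)$ cosets of the stabilisers of the points $\bar\gamma_i-\bar\gamma_j$. If a group is covered by $n$ cosets of subgroups, then one of these subgroups has index at most $n$ \cite{Neu}. The result follows.
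\end{proof}

\section{Vojta's method with small additive co-ordinates}\label{s:vojta}

\subsection{Preliminaries on heights}
Write $T\times V$ as a product of copies of $\G_m$ and $\G_a$, and complete each to $\P^1$. This yields the usual compactification $p:G^c\to A$ of $G$, a fibre product of $\P^1$-bundles. Its boundary $D=D_T+D_V$ is very ample on the fibres of $p$. Each component of $D$ is pulled back from a section of one of the $\P^1$-bundles which has numerically trivial normal bundle, so $D$ is nef.

Fix a symmetric line bundle $L$ giving a projectively normal embedding of $A$, and denote its pull-back to $G^c$ also by $L$. Fix $q$ such that $\cl B:=D+qL$ is very ample.

For a point $x$ of $G(\Qbar)$ or of $S(\Qbar)$, let $|x|^2$ be the N\'eron-Tate height with respect to $L$ of its image in $A$. Let $\|x\|$ be the canonical height with respect to $D_T$, which depends only on the image of $x$ in $S$. Both $|\cdot|$ and $\|\cdot\|$ extend to seminorms on $S(\Qbar)\otimes\R$, and $\|u\|=2\sum_lh(u_l)$ for $u\in T$; see \cite{Voj,Rem03}. For $x\in S(\Qbar)$ put
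\[H(x):=2+|x|^2+\|x\|.\]
This is comparable to an ample height, so it has the Northcott property. Let $h_V\geq0$ be a height for $D_V$, pulled back from $G/T$. On $G(\Qbar)$, the quantities $1+h(g)$ and $H(\bar g)+h_V(g)$ are comparable.

The maps $G\to S$ and $S\to A$ have sections over finite open covers. So any algebraic point has a lift along either map, over the same field and of comparable height.

\begin{lemma}\label{l:heights}\mbox{}
\begin{enumerate}[(i)]
\item Suppose $a_0g_0=\sum_{i=1}^\rho a_ig_i$ in $G(\Qbar)$, where $\rho\leq r$ and the $a_i$ are integers with $a_0\neq0$ and $|a_i|\leq N$. Then $h_V(g_0)\ll1+\log N+\sum_{i=1}^\rho h_V(g_i)$.
\item Any $g\in G(\Qbar)$ can be written as $Q+u$ with $u\in T(\Qbar)$ and $\|Q\|\ll1+|g|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Treating each component of $D_V$ separately, we may assume that $T=0$ and $V=\G_a$. Cover $A$ by finitely many affine open sets $U_\alpha$ carrying sections $\sigma_\alpha$ of $p$. Since $A$ is projective, it is the union of $M_k$-bounded subsets $E_\alpha$ of the $U_\alpha$ \cite[Section~2.6]{BG}. For each absolute value $v$ and each $g$, choose $\alpha$ with $(p(g),v)\in E_\alpha$, and set $w_v(g):=g-\sigma_\alpha(p(g))\in\G_a$. Then $\log^+|w_v|_v$ is a local height for $D_V$.

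The expression $\sigma_\alpha(x)+\sigma_{\alpha'}(x')-\sigma_{\alpha''}(x+x')$ is a regular function on the open subset of $U_\alpha\times U_{\alpha'}$ where $x+x'\in U_{\alpha''}$. Hence
\[|w_v(g+g')-w_v(g)-w_v(g')|_v\leq c_v,\]
where $c_v\geq1$ depends only on the place of $k$ below $v$, and equals $1$ for almost all places. So $|a_0w_v(g_0)-\sum_ia_iw_v(g_i)|_v$ is at most $c_v$ for finite $v$, and is $O(Nc_v)$ for infinite $v$. Therefore
\[\log^+|w_v(g_0)|_v\leq\log^+|a_0^{-1}|_v+\log c_v+\sum_{i=1}^\rho\log^+|w_v(g_i)|_v,\]
up to an additional $O(1+\log N)$ at infinite places. Now sum over $v$.

(ii) Let $n:=1+\lceil|g|\rceil$, and take $P\in A(\Qbar)$ with $nP=p(g)$. Then $P$ has bounded height, so it has a lift $P'\in S(\Qbar)$ of bounded height. Put $u:=\bar g-nP'\in T$ and $Q:=g-u$. Then $\|Q\|=n\|P'\|$.
\end{proof}

\subsection{Intersection numbers}\label{ss:int}
The decomposition in Lemma~\ref{l:heights}(ii) lets us work on $G\times T$, with the whole boundary of the first factor regarded as negligible.

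Let $\add:G\times T\to G$ be $(Q,u)\mapsto Q+u$. Let $Y\subseteq G$ be an irreducible subvariety, and let $X$ be the closure of $\add^{-1}(Y)$ in $G^c\times(\P^1)^t$. It is irreducible. Fix $m:=\dim(G\times T)+2$, and write points of $X^m$ as $(Q_i,u_i)_i$, with $i$ read modulo $m$. A subscript $i$ on a line bundle denotes its pull-back from the $i$th factor.

Given positive integers $s_1,\dots,s_m$, put $a_i:=s_i^2$. For $e=(i,l)$ with $1\leq l\leq t$, let
\[f_e:=u_{i,l}^{a_i}/u_{i+1,l}^{a_{i+1}}.\]
Let $\cl X\subseteq X^m\times(\P^1)^{mt}$ be the closure of the graph of $(f_e)_e$, and let $\cl T_e:=f_e^*\cl O(1)$ on $\cl X$. Set
\[\cl F^\pm:=\sum_i\bigl(s_ip(Q_i)\pm s_{i+1}p(Q_{i+1})\bigr)^*L,\qquad
\cl M_0:=\cl F^-+\sum_ia_iD_i,\qquad\cl M:=\cl M_0+\sum_e\cl T_e.\]
Then $\cl M$ is nef, and $\cl F^++\cl F^-=4\sum_ia_iL_i$.

\begin{lemma}\label{l:int}
Let $X_1,\dots,X_m\subseteq X$ be irreducible subvarieties, each containing a point of $\add^{-1}(Y^\circ)$. Let $\cl Y\subseteq\cl X$ be the strict transform of $\prod_iX_i$, and $n:=\dim\cl Y$. Then $\cl M^n\cdot\cl Y\geq\prod_ia_i^{\dim X_i}$.
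\end{lemma}
\begin{proof}
We work over $\C$. It suffices to establish the two steps below. The first is modelled on the corresponding homogeneity in \cite{Voj}, and we prove it by a standard toric degeneration.

\underline{Step I}: $\cl M^n\cdot\cl Y$ is $\prod_ia_i^{\dim X_i}$ times its value for $s=(1,\dots,1)$.

Since $\cl T_e^2=0$, it is enough to prove this homogeneity for $\cl M_0^{n-|E|}\cdot\prod_{e\in E}\cl T_e\cdot\cl Y$, for each set $E$ of indices. Replace each $X_i$ with a resolution on which the zeros and poles of the $u_{i,l}$ lie in a simple normal crossings divisor. Let $\partial_\alpha$ be the resulting boundary divisors of $\prod_iX_i$. The number in question is $\cl M_0^{n-|E|}\cdot\Phi_c$, where $c\in(\C^\times)^E$ is general and $\Phi_c$ is the closure of the fibre over $c$ of $f_E:=(f_e)_{e\in E}$ on the complement of the boundary.

If $\partial_\alpha$ comes from the factor $i(\alpha)$, then the vector of orders of $f_E$ along it is $a_{i(\alpha)}v_\alpha$, where $v_\alpha\in\Z^E$ does not depend on $s$. Choose $w\in\Z^E$ lying in no proper subspace spanned by some of the $v_\alpha$. Let $\Phi$ be the limit as $\tau\to0$ of the cycles $\Phi_{c\tau^w}$.

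Suppose a point of $\Phi$ lies on exactly the divisors $\partial_\alpha$, $\alpha\in\sigma$, with local equations $x_\alpha$. Near this point, on $\Phi_{c\tau^w}$ we have
\[w\log|\tau|=\sum_{\alpha\in\sigma}a_{i(\alpha)}v_\alpha\log|x_\alpha|+O(1).\]
So $w$ lies in the closed cone spanned by $(v_\alpha)_{\alpha\in\sigma}$, whence $|\sigma|\geq|E|$. As $\Phi$ has pure codimension $|E|$, it is a combination of boundary strata $Z=\prod_iZ_i$ for which $(v_\alpha)_{\alpha\in\sigma}$ is a basis of $\Q^E$ with $w$ interior to its cone. This condition on $Z$ does not involve $s$.

At a general point of any such stratum, we can multiply the $x_\alpha$ by units so as to make $f_E$ monomial in them. The fibre then consists of $|\det(a_{i(\alpha)}v_\alpha)_\alpha|$ parallel sheets, all converging to $Z$. So $Z$ has multiplicity $|\det(v_\alpha)_\alpha|\prod_ia_i^{\operatorname{codim}Z_i}$ in $\Phi$.

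Finally, consider the ring automorphism of $H^*(Z,\Q)=\bigotimes_iH^*(Z_i,\Q)$ which multiplies $H^j(Z_i,\Q)$ by $s_i^j$. Since $H^2(A,\Q)=\bigwedge^2H^1(A,\Q)$, it takes the class of $\cl M_0$ for $s=(1,\dots,1)$ to the class of $\cl M_0$ for $s$. So $\cl M_0^{\dim Z}\cdot Z$ scales by $\prod_ia_i^{\dim Z_i}$, which completes the step.

\underline{Step II}: if $s=(1,\dots,1)$, then $\cl M^n\cdot\cl Y>0$.

Let $\delta:\cl Y\dashrightarrow(G^c\times(\P^1)^t)^m$ be the difference map $(y_i)_i\mapsto(y_i-y_{i+1})_i$. Pass to a smooth model of $\cl Y$ on which it is a morphism. Let $\cl H$ be the pull-back under $\delta$ of the very ample bundle $\sum_i(\cl B+\cl O(1,\dots,1))_i$. Then
\[\cl H=q\cl F^-+\sum_e\cl T_e+D',\]
where $D'$ is an effective divisor supported in $\bigcup_iD_i$. Now $\cl F^-$ and the $\cl T_e$ are globally generated, and the $D_i$ are effective on $\cl Y$. So $c\cl M-\cl H$ and $c\cl M-D_1$ are effective for large $c$. All of $\cl M$, $\cl H$ and $D_1$ are nef, so with $n':=\dim\delta(\cl Y)$ we obtain
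\[c^n\cl M^n\cdot\cl Y\geq\cl H^{n'}\cdot D_1^{n-n'}\cdot\cl Y.\]
It therefore suffices to show that $D_1$ is big on each component of a general fibre of $\delta$.

Identify the tangent spaces of $G\times T$ with its Lie algebra. At a general point $(y_i)_i$, the kernel of $d\delta$ is the diagonal copy of $\bigcap_iT_{y_i}X_i$. Since $m>\dim(G\times T)$, there is $i$ such that for general $(y_j)_j$ the space $\mathfrak h:=\bigcap_{j<i}T_{y_j}X_j$ is contained in $T_{y_i}X_i$. Fixing $(y_j)_{j<i}$ and varying $y_i$, we see that $X_i\cap(G\times T)$ is invariant under $\exp(\mathfrak h)$, and so under its Zariski closure $J$. As $X_i$ contains a point of $\add^{-1}(Y^\circ)$, it follows that $\add(J)\leq V$.

So the kernel of $d\delta$ is tangent to the diagonal copy of the group $R:=\add^{-1}(V)$, and each component of a general fibre is generically contained in a coset of this diagonal copy. The projection to $G$ maps $R$ isomorphically onto $T\times V$. Hence $Q_1$ maps such a component birationally onto a subvariety of a fibre of $p$, where $D$ is ample.
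\end{proof}

\subsection{Points of rapidly increasing height}
We use R\'emond's generalised Vojta inequality \cite{Rem05}, as corrected and extended by Dill. The following is the case of it in which all factors are equal, $\theta=1$ and $\omega=0$.

\begin{fact}[{\cite[Theorem~1.1]{Dill}}]\label{f:remond}
Let $X\subseteq\P^N$ be an irreducible projective variety of positive dimension over $\Qbar$. Let $m\geq2$, let $a_1,\dots,a_m$ be positive integers, and let $\cl N:=\cl O(a_1,\dots,a_m)$ on $X^m$. Let $\cl X\to X^m$ be a morphism from an irreducible projective variety which is an isomorphism over an open set $U$, and let $x\in U(\Qbar)$. Let $\cl M$ be a nef and $\cl P$ a very ample line bundle on $\cl X$, with injections $\cl P\to t_1\cl N$ and $\cl P-\cl M\to t_2\cl N$ which are isomorphisms over $U$. Suppose that:
\begin{enumerate}[(a)]
\item $\cl P$ has a system of homogeneous co-ordinates $\Xi$ consisting of monomials of multidegree $t_1a$;
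\item $\cl P-\cl M$ is generated by a family $Z$ of at most $M$ polynomials of multidegree $t_2a$, the family of whose coefficients has height at most $M\sum_ia_i$;
\item for all irreducible subvarieties $X_i\subseteq X$ with $x_i\in X_i$, the strict transform $\cl Y$ of $\prod_iX_i$ satisfies $\cl M^{\dim\cl Y}\cdot\cl Y\geq\prod_ia_i^{\dim X_i}$.
\end{enumerate}
There is $c$, depending only on $N$, $m$, $\deg X$, $t_1$, $t_2$ and $M$, such that if $a_i\geq ca_{i+1}$ for $i<m$ and $h(x_i)\geq c(1+h(X))$ for all $i$, then
\[\sum_ia_ih(x_i)\leq c\bigl(h(\Xi(x))-h(Z(x))\bigr).\]
Here $h(X)$ is the normalised height of $X$, defined by its Chow form.
\end{fact}

\begin{proposition}\label{p:vojta}
For all $d$ and $r$ there are $\eta>0$ and $n$ such that the following is impossible: $Y=W_b$ is irreducible, with $b$ algebraic; the points $g_1,\dots,g_n\in Y^\circ(\Qbar)$ generate a group of rank at most $r$; and, with $H_j:=H(\bar g_j)$,
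\[1+h(b)\leq\eta H_1,\qquad H_j\leq\eta H_{j+1}\ \ (j<n),\qquad h_V(g_j)\leq\eta H_j\ \ (j\leq n).\]
\end{proposition}
\begin{proof}
Suppose we have such data. The implied constants below do not depend on $\eta$, which we will take small; $n$ is then taken large. In particular $\dim Y>0$.

Let $4^{e_j}\leq H_j<4^{e_j+1}$ with $e_j\in\N$. The vectors $2^{-e_j}\bar g_j$ and $4^{-e_j}\bar g_j$ are bounded for $|\cdot|$ and $\|\cdot\|$ respectively, and they lie in a real vector space of dimension at most $r$. By the pigeonhole principle we can pass to a subsequence, renamed $g_1,\dots,g_m$ with $m$ as in Section~\ref{ss:int}, such that for all $i,j$,
\begin{equation}\label{e:cone}
|2^{-e_i}\bar g_i-2^{-e_j}\bar g_j|\leq\eta,\qquad\|4^{-e_i}\bar g_i-4^{-e_j}\bar g_j\|\leq\eta.
\end{equation}
Put $s_i:=2^{e_m-e_i}$. Then $a_iH_i$ is comparable to $4^{e_m}$, and $a_i\gg\eta^{-1}a_{i+1}$ for $i<m$. Write $g_i=Q_i+u_i$ as in Lemma~\ref{l:heights}(ii), and set $x_i:=(Q_i,u_i)\in X$.

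We verify the hypotheses of Fact~\ref{f:remond} for the $\cl X$ and $\cl M$ of Section~\ref{ss:int}. Let $y$ and $z$ be bases of sections of $\cl B$ and $L$, and let $\cl O_T:=\cl O(1,\dots,1)$ on $(\P^1)^t$. Embed $X$ by $\cl B+L+\cl O_T$, using the Segre co-ordinates formed from $y$, $z$ and the co-ordinates on each $\P^1$. As $b$ varies, $X$ varies in a fixed algebraic family, whose Chow forms are given piecewise by finitely many tuples of polynomials in $b$. So $\deg X$ is bounded and $h(X)\ll1+h(b)$. Also $H_i\ll1+h(x_i)$. Thus the conditions on the $a_i$ and the $h(x_i)$ hold when $\eta$ is small, and (c) is Lemma~\ref{l:int}.

Set
\[\cl P:=\sum_e\cl T_e+\sum_ia_i(4\cl B+4L+2\cl O_T)_i.\]
The monomials which define the $f_e$ give an injection $\sum_e\cl T_e\to\sum_i2a_i(\cl O_T)_i$, which is an isomorphism over $(G\times T)^m$. So (a) holds with $t_1=4$, where $\Xi$ is the Segre-Veronese system of all products of co-ordinates. Next,
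\[\cl P-\cl M=\cl F^++\sum_ia_i(3\cl B+qL+2\cl O_T)_i.\]
This is generated by the products, over all $i$, of one section $z_l(s_ip(Q_i)+s_{i+1}p(Q_{i+1}))$, one power $y_j^{3a_i}$, one power $z_{l'}^{qa_i}$, and the $2a_i$th power of one co-ordinate from each $\P^1$. There are boundedly many such products.

By the theorem of the cube and projective normality, the $z_l(P+P')z_{l'}(P-P')$ are forms of bidegree $(2,2)$ in $(z(P),z(P'))$, and the $z_l(2P)$ are forms of degree $4$ in $z(P)$. Iterating, for $s$ and $s'$ powers of $2$ the $z_l(sP+s'P')z_{l'}(sP-s'P')$ are forms of bidegree $(2s^2,2s'^2)$, the family of whose coefficients has height $O(s^2+s'^2)$.

Multiply all our generators by one section $\prod_iz_{l_i}(s_ip(Q_i)-s_{i+1}p(Q_{i+1}))$ of $\cl F^-$, and by one monomial which brings the degree in each group of variables up to $(q+4)a_i$, both chosen not to vanish at $x$. This gives (b), with $t_2=q+4$ and $M$ bounded. We take $U$ to be the part of $X^m\cap(G\times T)^m$ where neither of these two multipliers vanishes.

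Computing the heights of $\Xi(x)$ and $Z(x)$ factor by factor, and using the parallelogram law on $A$, Fact~\ref{f:remond} yields
\[4^{e_m}\ll\sum_i\Bigl(|s_iQ_i-s_{i+1}Q_{i+1}|^2+\|a_iu_i-a_{i+1}u_{i+1}\|+a_i\bigl(1+\|Q_i\|+h_V(Q_i)\bigr)\Bigr).\]
Now $p(Q_i)=p(g_i)$ and $h_V(Q_i)=h_V(g_i)\leq\eta H_i$. Since $H_i\geq\eta^{-1}$, we also have $1+\|Q_i\|\ll H_i^{1/2}\leq\eta^{1/2}H_i$. Together with \eqref{e:cone} and $u_i=g_i-Q_i$, these show that the right hand side is $O(\eta^{1/2}4^{e_m})$. For small $\eta$ this is a contradiction.
\end{proof}

\section{Uniform Mordell-Lang}\label{s:main}

\subsection{Torsion points and linear relations}
We need two further known results. The first follows from Hrushovski's uniform version of Hindry's Manin-Mumford theorem for commutative algebraic groups.

\begin{fact}[\cite{Hin}, {\cite[Theorem~1.1.1]{Hr}}]\label{f:MM}
If $W\subseteq G$ is a closed subset over $\Qbar$ of complexity at most $d$, then $W^\circ$ contains boundedly many torsion points.
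\end{fact}

\begin{fact}\label{f:masser}
For each $n$ there is $C=C(S,n)$ with the following property. Let $x_1,\dots,x_n\in S(k')$, where $[k':k]\leq\Delta$ and $H(x_i)\leq H$. Then the group $\{a\in\Z^n:\sum_ia_ix_i=0\}$ has a finite index subgroup generated by vectors of sup norm at most $(\Delta H)^C$.
\end{fact}
\begin{proof}
For abelian varieties and for $\G_m$, this is due to Masser \cite{Mas88}, using the polynomial bounds on torsion and on small heights in \cite{Mas84}. In general, apply it first to the images in $A$. Evaluating a maximal independent set of the resulting relations at the $x_i$ gives at most $n$ points of $T(k')$, of height at most $(\Delta H)^{C'}$. Now repeat the argument with each co-ordinate of $T$ in turn.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
It remains to prove (I)$\Rightarrow$(III).

Choose a homomorphism $\Gamma\to\Q^r$ with torsion kernel. Replace $G$ with $G\times\G_a^r$, replace $\Gamma$ with the graph of this homomorphism, and replace $W$ with $W\times\G_a^r$. This preserves (I) and the size of $W^\circ\cap\Gamma$. So we may assume that $G=G_1\times\G_a^r$, with second projection $\nu$, and that
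\begin{equation}\label{e:framed}
\Gamma\cap V=0,\qquad\nu(\Gamma)\subseteq\Q^r,\qquad\Gamma\cap\ker\nu\text{ is torsion}.
\end{equation}
We prove the bound for all $\Gamma$ satisfying \eqref{e:framed} and all $d$, by induction on $\dim W$. The case of dimension $0$ is clear. So we may assume that $W=Y$ is irreducible of positive dimension. Let $\Sigma\subseteq Y^\circ\cap\Gamma$ be finite; we must bound $|\Sigma|$. Note that $\pi$ is injective on $\Sigma$.

Let $\Theta$ be the family of maps $G\to G$ consisting of a translation followed by an automorphism of the form
\[(g,x)\mapsto(g+\mu_1x,\ \mu_2x),\qquad\mu_1:\G_a^r\to V\cap G_1\text{ linear},\quad\mu_2\in\operatorname{GL}_r.\]
These maps preserve specialness, and they induce translations on $S$. As $\Theta$ is an algebraic family, there is a bounded $e$ such that $\theta(Y)$ has complexity at most $e$ for all $\theta\in\Theta$. By the inductive hypothesis, a proper closed subset of $Y$ of bounded complexity contains boundedly many points of $\Sigma$. So there is a bounded $m_0\geq2$ such that for every $I\subseteq\Sigma$ with $|I|\geq m_0$:
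\begin{enumerate}[(A)]
\item $\nu(Y)$ is contained in the affine span of $\nu(I)$;
\item for each $\theta\in\Theta$, the variety $\theta(Y)$ is the zero set in $G$ of the forms of degree $e$ which vanish on $\theta(I)$.
\end{enumerate}

Let $m$ be given by Proposition~\ref{p:deg}. It applies to any $m$ points of $\Sigma$, since $\Gamma$ has rank at most $r$. So the equivalence relation $\bar\gamma-\bar\gamma'\in S(\Qbar)$ has fewer than $m$ classes on $\Sigma$, and we may assume that it has only one. For $I\subseteq\Sigma$, put
\[k_I:=k(\bar\gamma-\bar\gamma':\gamma,\gamma'\in I),\qquad H(I):=\max_{\gamma,\gamma'\in I}H(\bar\gamma-\bar\gamma').\]

\begin{claim}\label{c:norm}
Let $I\subseteq\Sigma$ with $|I|\geq m_0$, and let $\gamma_0\in I$. There are $\theta\in\Theta$ with $\theta(\gamma_0)=0$, and $\Z$-linearly independent points $g'_1,\dots,g'_\rho\in\theta(I)\cap G(k_I)$ with $\rho\leq r$ and $h(g'_i)\ll H(I)$, such that every element of $\theta(\Sigma)$ has a non-zero multiple in $\langle g'_1,\dots,g'_\rho\rangle$.

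Moreover, $[k_{I\cup\{\gamma\}}:k_I]$ is bounded for $\gamma\in\Sigma$.
\end{claim}
\begin{proof}
By (A), there are $\gamma_1,\dots,\gamma_\rho\in I$ such that the $\nu(\gamma_i-\gamma_0)$ form a basis of the $\Q$-span of $\nu(\Sigma-\gamma_0)$. By \eqref{e:framed}, each element of $\Sigma-\gamma_0$ has a non-zero multiple in the group generated by the $\gamma_i-\gamma_0$.

Lift $\bar\gamma_i-\bar\gamma_0$ to a point of $G_1(k_I)$ of height $O(H(I))$, and let $g'_i\in G$ be the pair consisting of this lift and the $i$th standard basis vector of $\G_a^r$. Since the $\nu(\gamma_i-\gamma_0)$ are linearly independent, we can choose $\mu_1$ and $\mu_2$ so that the resulting automorphism takes each $\gamma_i-\gamma_0$ to $g'_i$. This gives $\theta$.

Let $\gamma\in\Sigma$ and $g:=\theta(\gamma)$, so that $\bar g=\bar\gamma-\bar\gamma_0$. A non-zero multiple of $g$ is $k_I$-rational. So $g$ is algebraic, and its conjugates over $k_I$ differ from it by torsion points. If $\gamma\in I$, these torsion points lie in $V$, and so they vanish. Hence $\theta(I)\subseteq G(k_I)$, and by (B), $\theta(Y)$ is defined over $k_I$. For arbitrary $\gamma$, the conjugates of $g$ over $k_I$ therefore lie in $\theta(Y)^\circ$. Fact~\ref{f:MM}, applied to $\theta(Y)-g$, bounds their number.
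\end{proof}

\begin{claim}\label{c:deg}
There is a bounded $m_1\geq m_0$ such that $[k_I:k]\ll H(I)$ whenever $I\subseteq\Sigma$ and $m_1\leq|I|\leq m_1+1$.
\end{claim}
\begin{proof}
By Ramsey's theorem, choose $m_1\geq m_0$ so that every graph on $m_1$ vertices contains a clique of size $m_0$ or an independent set of size $m$. Let $\Delta:=[k_I:k]$.

Take any $m$ points of $I$, and apply Fact~\ref{f:masser} to the images in $S$ of their differences from the first of them. Since $\Gamma\cap V=0$, the resulting relations hold in $G$. So the hypothesis of Proposition~\ref{p:deg} holds for these points with $N:=(\Delta H(I))^C$, for a bounded $C$.

Let $\eps:=1/(2Cm_0)$. Join two points of $I$ if their difference in $S$ satisfies the degree bound in Proposition~\ref{p:deg} for this $N$ and $\eps$. There is no independent set of size $m$, so there is a clique $I'$ of size $m_0$. Then $[k_{I'}:k]\ll N^{\eps m_0}$, while $[k_I:k_{I'}]$ is bounded by Claim~\ref{c:norm}. Hence $\Delta\ll(\Delta H(I))^{1/2}$, as required.
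\end{proof}

We note two properties of the function $H$ on subsets $\Sigma'\subseteq\Sigma$. First, $|\Sigma'|$ is bounded in terms of $H(\Sigma')$. Indeed, if $|\Sigma'|\geq m_1$ then by Claim~\ref{c:deg} each $\bar\gamma-\bar\gamma'$ with $\gamma,\gamma'\in\Sigma'$ has degree $O(H(\Sigma'))$, so Northcott's theorem applies. Second, for any $\eps>0$ we can partition $\Sigma'$ into $O_\eps(1)$ sets $\Sigma''$ with $H(\Sigma'')\leq2+\eps H(\Sigma')$. This holds because $|\cdot|$ and $\|\cdot\|$ are seminorms on the span of the differences, which has dimension at most $r$.

Let $\eta$ and $n$ be given by Proposition~\ref{p:vojta} for $e$ and $r$, and let $\eps>0$ be small. If $|\Sigma|$ exceeds a bound depending on $\eps$, then these two properties provide a chain $\Sigma_0\subseteq\Sigma_1\subseteq\dots\subseteq\Sigma_n=\Sigma$ with $|\Sigma_0|\geq m_1$ such that the numbers $R_j:=H(\Sigma_j)$ satisfy
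\[R_0\geq2/\eps,\qquad R_{j-1}\leq2\eps R_j.\]
Choose $I\subseteq\Sigma_0$ of size $m_1$ and $\gamma_0\in I$, and apply Claim~\ref{c:norm}.

Let $\gamma\in\Sigma_j$ and $g:=\theta(\gamma)$. By Claim~\ref{c:deg} and Fact~\ref{f:masser}, the points $\bar g,\bar g'_1,\dots,\bar g'_\rho$ satisfy a non-trivial relation with coefficients of absolute value at most $R_j^{O(1)}$. Since $\Gamma\cap V=0$, this relation holds between $g,g'_1,\dots,g'_\rho$, and the coefficient of $g$ is non-zero because the $g'_i$ are independent. By Lemma~\ref{l:heights}(i),
\begin{equation}\label{e:hV}
h_V(g)\ll R_0+\log R_j.
\end{equation}
Taking $j=0$, we see that the points of $\theta(I)$ have height $O(R_0)$. By (B) and Cramer's rule, $\theta(Y)$ is then cut out by forms of degree $e$ whose tuple of coefficients $b$ satisfies $1+h(b)\ll R_0$.

Since $H(x-x')\leq2H(x)+2H(x')$, for each $1\leq j\leq n$ there is $g_j\in\theta(\Sigma_j)$ such that $H_j:=H(\bar g_j)$ satisfies $R_j/4\leq H_j\leq R_j$. Then $1+h(b)\ll\eps H_1$ and $H_j\ll\eps H_{j+1}$, and by \eqref{e:hV} we have $h_V(g_j)\ll\eps^{1/2}H_j$. The $g_j$ lie in $\theta(Y)^\circ$ and generate a group of rank at most $r$. If $\eps$ is small enough in terms of $G$, $d$ and $r$, this contradicts Proposition~\ref{p:vojta}. So $|\Sigma|$ is bounded, and Theorem~\ref{t:main} is proved.\qed

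\begin{question}
Our bound is not explicit, and it depends on $G$. Does Theorem~\ref{t:main} hold for all complex $G$, with a bound $c^{r+1}$ where $c$ depends only on $d$ and on the dimension and degree of $G$, as it does for abelian varieties by \cite{GGK}?
\end{question}

\section{Applications}\label{s:app}

\subsection{Polynomial-exponential equations}
\begin{proof}[Proof of Corollary~\ref{c:polexp}]
Let $T$ be the quotient of $\G_m^l$ by the diagonal, and let $G:=\G_a^r\times T$. Put
\[W:=\Bigl\{(x,[y]):\sum_iP_i(x)y_i=0\Bigr\},\qquad\Gamma:=\{(x,[\alpha_1^x:\dots:\alpha_l^x]):x\in\Z^r\}.\]
The hypothesis on the $\alpha_i$ says exactly that $\Gamma\cap V=0$. The almost semiabelian subgroups of $G$ are the subtori of $T$. So if $(x,[y])\in W$ is special, there is a non-constant $w\in\Z^l$ such that $\sum_iP_i(x)y_i\tau^{w_i}=0$ identically in $\tau$. The terms with a given value of $w_i$ then form a vanishing proper subsum. Thus the solutions to be counted give distinct points of $W^\circ\cap\Gamma$, and Theorem~\ref{t:main} applies.
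\end{proof}

\subsection{Non-degenerate subgroups}
To pass from $\Qbar$ to arbitrary fields, we combine N\'eron's specialisation theorem \cite[Section~11.1]{Ser} with its analogue for endomorphisms \cite[Section~1]{Noot}. Both are applications of Hilbert's irreducibility theorem, and so they can be applied simultaneously.

\begin{fact}\label{f:spec}
Let $\cl A\to B$ be an abelian scheme over an irreducible variety over $\Qbar$, with dual $\cl A^\vee$, and fix a finitely generated group of sections of $\cl A\times\cl A^\vee\times\G_m$. There is $s\in B(\Qbar)$ at which this group specialises injectively, and such that every endomorphism of $\cl A_s$ comes from the geometric generic fibre.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{t:nondeg}]
If $S=0$ then $G_0=0$ and there is nothing to prove. So assume $S\neq0$. Then $\Gamma$ is torsion-free and $\Gamma\cap V=0$.

\underline{Step I}: $G$ is defined over $\Qbar$, and $\Gamma\leq G(\C)$ has finite rank.

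We use induction on $\dim G$. By Theorem~\ref{t:main} and Lemma~\ref{l:list}, all but boundedly many points of $W\cap\Gamma$ lie in one of the closed sets $W_J:=\{w:w+J\subseteq W\}$, $J\in\cl J$. If $J=G_0$, these points are as required. Otherwise $\pi(J)\neq S$ by Fact~\ref{f:decomp}, so $\Gamma$ embeds in $G/J$ as a non-degenerate subgroup. Since $(G/J)_0=G_0/J$, we conclude by applying the inductive hypothesis to $W_J/J$, which has bounded complexity.

\underline{Step II}: the general case.

Identify $\Gamma$ with $\Z^r$, and let $\phi:\Z^r\to G_0(K)$ be its projection along $V_0$. The $V_0$-component of $x\in\Z^r$ is linear in $x$. For a suitable $e$ depending only on $G$ and $d$, fix monomials $M_j$ of degree $e$ which form a basis for the restrictions of forms of degree $e$ to $G_0$. Then the conditions $\gamma\in W$ and $\gamma+G_0\not\subseteq W$ imply, for one of boundedly many polynomials $F(x,y)=\sum_jc_j(x)M_j(y)$ over $K$ with $\deg c_j\leq e$, that
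\begin{equation}\label{e:F}
F(x,\phi(x))=0\qquad\text{and}\qquad(c_j(x))_j\neq0.
\end{equation}
So it suffices to bound the number of $x\in\Z^r$ satisfying \eqref{e:F}, independently of $F$.

Spread out $G_0$, its embedding, its quotients $S$ and $A$, the endomorphisms of $A$, the characters of $S$, and the map $\phi$ over $B=\operatorname{Spec}R$, where $R\subseteq K$ is a finitely generated $\Qbar$-algebra. A connected commutative group is almost semiabelian if and only if it has no quotient $\G_a$. This is equivalent to injectivity of the linear map, from the dual of its maximal vector subgroup to $H^1(A,\cl O_A)$, which classifies the extension. So after shrinking $B$, all fibres $G_{0,s}$ are almost semiabelian, and the $M_j$ are linearly independent on each of them.

A proper connected subgroup of $S$ either has proper image in $A$, or has a non-trivial torus as quotient. So non-degeneracy says that for $x\neq0$, the image of $\phi(x)$ is killed by no non-zero element of $\End(A)$ and by no non-trivial character of $S$. The characters of $S$ form the kernel of the map $\operatorname{Hom}(T,\G_m)\to A^\vee$ which classifies $S$. Apply Fact~\ref{f:spec} to the product of $\End(A)\cdot p(\Gamma)$, the image of $\operatorname{Hom}(T,\G_m)$ in $A^\vee$, and the group generated by the values on $\Gamma$ of the characters of $S$. We obtain $s\in B(\Qbar)$ such that $A_s$ has no new endomorphisms, $S_s$ has no new characters, and the graph of $\phi_s:\Z^r\to G_{0,s}(\Qbar)$ is non-degenerate in $\G_a^r\times G_{0,s}$. Note that $s$ does not depend on $F$.

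Extend $s:R\to\Qbar$ to a place of $K$ with residue field $\Qbar$. The $\Qbar$-span of the coefficients of $F$ has a basis $(\omega_i)_i$ whose elements have distinct valuations. Write $F=\sum_i\omega_iF_i$, where each $F_i$ is of the same form as $F$ but has coefficients in $\Qbar$; there are boundedly many $F_i$. Given $x$ satisfying \eqref{e:F}, take $\omega_i$ of least valuation such that $F_i(x,\cdot)\neq0$. Dividing by $\omega_i$ and reducing, we find that $F_i(x,\phi_s(x))=0$, while $F_i(x,\cdot)$ does not vanish identically on $G_{0,s}$. Step~I, applied in $\G_a^r\times G_{0,s}$, bounds the number of such $x$.
\end{proof}

\begin{remark}\label{r:question}
In the setting of \cite[Question~3.5]{BDZ}, $G$ is defined over an algebraically closed field $C\leq K$, and $\Gamma$ is generated by a tuple in $G^r(K)$ which lies in no proper algebraic subgroup over $C$. Every algebraic subgroup of $S$ is defined over $C$, so $\Gamma$ is non-degenerate. For fixed $d$ and $c$, the conclusion of Theorem~\ref{t:nondeg} passes to any elementary extension $(K^*,\Gamma^*)$ of $(K,\Gamma)$. Let $W$ be an infinite irreducible subvariety over $K^*$ in which $W\cap\Gamma^*$ is Zariski dense. Then the closed set $\{w:w+G_0\subseteq W\}$ is dense in $W$, so $W=G_0+W'$ for an irreducible $W'\subseteq V_0$. This is the conclusion asked for.
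\end{remark}

\subsection{Extensions by the additive group}
\begin{proof}[Proof of Theorem~\ref{t:Ga}]
Quotienting by the stabiliser of $Y$, we may assume that this stabiliser is trivial; now $T=0$ and $\dim V\leq1$. Suppose for a contradiction that $\dim Y>0$. By Lemma~\ref{l:list}, $Y^\circ$ is open and dense in $Y$. Since $\dim V\leq1$ and the stabiliser is trivial, $p|_Y$ is generically finite onto its image. So if $Y^c$ is the closure of $Y$ in $G^c$, then $Z:=p(Y^c\cap D)$ is a proper closed subset of $p(Y^c)$.

Let $k$ be a number field over which $G$, $Y$ and the points of $\Gamma$ are defined. The points $g\in Y^\circ\cap\Gamma$ with $p(g)\notin Z$ are dense in $Y$, so $H(\bar g)$ is unbounded on them by Northcott's theorem. As $\Gamma$ is finitely generated, its points are integral with respect to $D$ outside a fixed finite set of places. At each place $v$ in this set, the local height of $g$ with respect to $D$ is at most a constant times $1+\lambda_{Z,v}(p(g))$, where $\lambda_{Z,v}\geq0$ is a local height for $Z$. By \cite[Theorem~2]{Fal91}, for each $\eps>0$ only finitely many $P\in A(k)\setminus Z$ satisfy $\lambda_{Z,v}(P)\geq\eps H(P)$. Hence $h_V(g)=o(H(\bar g))$ as $H(\bar g)\to\infty$. A sequence of such points $g$ whose heights increase sufficiently fast now contradicts Proposition~\ref{p:vojta}.
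\end{proof}

\begin{thebibliography}{99}
\bibitem{Ax} J.~Ax, \emph{Some topics in differential algebraic geometry I: analytic subgroups of algebraic groups}, Amer. J. Math. 94 (1972).
\bibitem{BDZ} M.~Bays, J.~Dobrowolski, T.~Zou, \emph{Elekes-Szab\'o for groups, and approximate subgroups in weak general position}, Discrete Analysis 2023:6.
\bibitem{Ber} D.~Bertrand, \emph{Schanuel's conjecture for non-isoconstant elliptic curves over function fields}, in Model theory with applications to algebra and analysis, Vol.~1, Cambridge Univ. Press, 2008.
\bibitem{BG} E.~Bombieri, W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.
\bibitem{CSZ} P.~Corvaja, W.~M.~Schmidt, U.~Zannier, \emph{The Diophantine equation $\alpha_1^{x_1}\cdots\alpha_n^{x_n}=f(x_1,\dots,x_n)$. II}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{Dill} G.~A.~Dill, \emph{Generalized Vojta-R\'emond inequality}, Int. J. Number Theory 16 (2020); arXiv:1811.07784.
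\bibitem{vdDM} L.~van den Dries, C.~Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).
\bibitem{ESS} J.-H.~Evertse, H.~P.~Schlickewei, W.~M.~Schmidt, \emph{Linear equations in variables which lie in a multiplicative group}, Ann. of Math. 155 (2002).
\bibitem{Fal91} G.~Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991).
\bibitem{Fal94} G.~Faltings, \emph{The general case of S.~Lang's conjecture}, in Barsotti Symposium in Algebraic Geometry, Academic Press, 1994.
\bibitem{GGK} Z.~Gao, T.~Ge, L.~K\"uhne, \emph{The uniform Mordell-Lang conjecture}, arXiv:2105.15085.
\bibitem{GHSZ} D.~Ghioca, F.~Hu, T.~Scanlon, U.~Zannier, \emph{A variant of the Mordell-Lang conjecture}, Math. Res. Lett. 26 (2019); arXiv:1804.10561.
\bibitem{HP} P.~Habegger, J.~Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
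\bibitem{HLY} Z.~Han, W.~Luo, J.~Yu, \emph{Uniform Mordell-Lang conjecture for semiabelian varieties}, arXiv:2609.17233.
\bibitem{Hin} M.~Hindry, \emph{Autour d'une conjecture de Serge Lang}, Invent. Math. 94 (1988).
\bibitem{Hr} E.~Hrushovski, \emph{The Manin-Mumford conjecture and the model theory of difference fields}, Ann. Pure Appl. Logic 112 (2001).
\bibitem{HrP} E.~Hrushovski, A.~Pillay, \emph{Effective bounds for the number of transcendental points on subvarieties of semi-abelian varieties}, Amer. J. Math. 122 (2000).
\bibitem{Lau} M.~Laurent, \emph{\'Equations exponentielles-polyn\^omes et suites r\'ecurrentes lin\'eaires II}, J. Number Theory 31 (1989).
\bibitem{Mas84} D.~W.~Masser, \emph{Small values of the quadratic part of the N\'eron-Tate height on an abelian variety}, Compositio Math. 53 (1984).
\bibitem{Mas88} D.~W.~Masser, \emph{Linear relations on algebraic groups}, in New advances in transcendence theory, Cambridge Univ. Press, 1988.
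\bibitem{McQ} M.~McQuillan, \emph{Division points on semi-abelian varieties}, Invent. Math. 120 (1995).
\bibitem{MV} J.~S.~Morrow, P.~Vojta, \emph{The Green-Griffiths-Lang-Vojta conjecture for commutative algebraic groups with unipotent rank 1}, arXiv:2502.10379.
\bibitem{Neu} B.~H.~Neumann, \emph{Groups covered by finitely many cosets}, Publ. Math. Debrecen 3 (1954).
\bibitem{Noot} R.~Noot, \emph{Abelian varieties: Galois representation and properties of ordinary reduction}, Compositio Math. 97 (1995).
\bibitem{Pila} J.~Pila, \emph{O-minimality and the Andr\'e-Oort conjecture for $\C^n$}, Ann. of Math. 173 (2011).
\bibitem{PZ} J.~Pila, U.~Zannier, \emph{Rational points in periodic analytic sets and the Manin-Mumford conjecture}, Rend. Lincei Mat. Appl. 19 (2008).
\bibitem{Rem00} G.~R\'emond, \emph{D\'ecompte dans une conjecture de Lang}, Invent. Math. 142 (2000).
\bibitem{Rem03} G.~R\'emond, \emph{Approximation diophantienne sur les vari\'et\'es semi-ab\'eliennes}, Ann. Sci. \'Ec. Norm. Sup\'er. 36 (2003).
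\bibitem{Rem05} G.~R\'emond, \emph{In\'egalit\'e de Vojta g\'en\'eralis\'ee}, Bull. Soc. Math. France 133 (2005).
\bibitem{SS} H.~P.~Schlickewei, W.~M.~Schmidt, \emph{The number of solutions of polynomial-exponential equations}, Compositio Math. 120 (2000).
\bibitem{Sch} W.~M.~Schmidt, \emph{The zero multiplicity of linear recurrence sequences}, Acta Math. 182 (1999).
\bibitem{Ser} J.-P.~Serre, \emph{Lectures on the Mordell-Weil theorem}, Vieweg, 1989.
\bibitem{Voj} P.~Vojta, \emph{Integral points on subvarieties of semiabelian varieties, I}, Invent. Math. 126 (1996).
\bibitem{Ann} \emph{On Serre's uniformity question and the Bombieri-Lang conjecture}, arXiv:2612.13015.
\end{thebibliography}

\end{document}
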